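\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Teich}{\mathrm{Teich}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\begin{document}

\title[Isomonodromic deformations in logarithmic genus]{Isomonodromic deformations and stability of bundles in logarithmic genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_0$ be a compact Riemann surface of genus $g$, and let $E_0$ be a stable vector bundle of rank $r$ on it whose holonomy is dense in $\PU(r)$. We show that if $g\geq C\log r$, with $C$ an absolute constant, then the isomonodromic deformations of $\mathbb P(E_0)$ are dense in the moduli space of projective bundles of the same topological type. Equivalently, the holonomy has a dense mapping class group orbit. The bound on $g$ is optimal up to the value of $C$. For a holomorphic connection of rank $r$ with arbitrary monodromy, we show that the general isomonodromic deformation is semistable if $g\geq C(\log r)^2$. This was known for irreducible connections when $g\geq r^2/4$, and it fails for $g$ of the order of $\log r$.
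\end{abstract}

\maketitle

\section{Introduction}

Hilbert's twenty-first problem asks for a connection with prescribed monodromy on a trivial bundle. One way to look for it is to keep the monodromy fixed and move the Riemann surface, in the hope that the underlying bundle improves. In rank two this was carried out by Bolibruch on the sphere \cite{Bo} and by Heu in any genus \cite{He}. In positive genus, semistable bundles take the place of the trivial one. Biswas, Heu and Hurtubise \cite{BHH1,BHH2} took up the problem in any rank. For connections without poles it reads:

\emph{Let $(E_t\to X_t,\nabla_t)_{t\in\Teich_g}$ be the universal isomonodromic deformation of a holomorphic connection of rank $r$ on a compact Riemann surface of genus $g$. Is $E_t$ semistable for general $t$?}

Those papers assert that it always is. Landesman and Litt found an error in the argument, and showed that the answer depends on the rank.

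\begin{theorem}[{\cite{LL1}}]
Let $g\geq2$.
\begin{enumerate}
\item If the monodromy is irreducible and $r<2\sqrt{g+1}$, then $E_t$ is semistable for general $t$.
\item There is an irreducible connection, of rank at most exponential in $g$, for which no $E_t$ is semistable.
\end{enumerate}
\end{theorem}

The first part allows logarithmic poles, and Ramirez-Cote refined it to stability when $r<2\sqrt g$ \cite{RC}. That paper lists as open problems the gap between the two parts, and very stability in rank at least three; for rank two see \cite{BHH3}.

Behind the question lies the expectation that $E_t$ becomes as general as its monodromy group allows. For stable bundles, which correspond to irreducible representations in $\PU(r)$ by the theorem of Narasimhan and Seshadri, the strongest form of this is density in the moduli space. This is Goldman's question of which representations have a dense mapping class group orbit \cite{Go2}. Almost all of them do \cite{PiX}. Previte and Xia proved that for $\mathrm{SU}(2)$ a dense image suffices \cite{PrX}, while \cite{LL2} shows that representations of rank less than $\sqrt{g+1}$ with infinite image have infinite orbits. Our first result answers the question for representations with dense image, in a range of the optimal order.

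\begin{theorem}\label{A}
There is an absolute constant $C$ with the following property. Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, and let $r\geq 2$.
\begin{enumerate}
\item If $g\geq C\log r$ and $\rho:\pi_1(\Sigma)\to\PU(r)$ has dense image, then the mapping class group orbit of $\rho$ is dense in its connected component of $\Hom(\pi_1(\Sigma),\PU(r))/\PU(r)$.
\item For some $r\leq 8^g$ there is a $\rho$ with dense image whose orbit is a single point.
\end{enumerate}
\end{theorem}

In the first case every nonempty open condition on projective bundles of the given degree is met along the deformation. For instance, the general member is very stable, by \cite{La}. The second part follows from known properties of quantum representations; compare \cite{KS}. Our second result makes no assumption on the monodromy.

\begin{theorem}\label{B}
There is an absolute constant $C$ with the following property. Take any holomorphic connection of rank $r\geq2$ on a compact Riemann surface of genus $g\geq C(\log r)^2$. Then there is a proper closed complex analytic subset $\mathcal Y\subset\Teich_g$ such that $E_t$ is semistable for all $t\notin\mathcal Y$.
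\end{theorem}

Passing to the adjoint bundle gives the same for flat principal $G$--bundles, with $G$ connected reductive, when $g\geq C(\log\dim G)^2$. The least rank of a counterexample thus lies between $e^{c\sqrt g}$ and $e^{Cg}$. We do not close this remaining gap, and we do not treat connections with poles.

Both theorems are proved by restricting the monodromy to a random subsurface. Section 3 shows that a subspace almost invariant under simple loops is close to one that is invariant under a large subsurface. Section 4 gives irreducibility on small subsurfaces; the second logarithm in Theorem \ref{B} is lost only there. In Sections 5 and 6 we deduce that Goldman's twist flows \cite{Go1} move the monodromy in all directions. The last two sections draw the conclusions.

Several ideas are borrowed. Random subproducts come from computational group theory \cite{Ba}. The use of Hodge structures and integrality to study finite orbits follows \cite{LL2}, and the obstruction used in Section 5 is Keel's \cite{Ke}. Approximating twist flows by Dehn twists is the method of \cite{PrX}. Lemma \ref{generic} is a variant of a dimension count of Beilinson and Drinfeld \cite{BD}. Theorem \ref{A} uses \cite{GT}, and through it the classification of finite simple groups.

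\section{The space of markings}

\subsection{Handles and simple loops}
A \emph{bordered surface} is a compact connected oriented surface $M$ with one boundary component and a base point on it. Its mapping class group relative to the boundary, $\Lambda_M$, acts on the free group $\pi_1(M)$. A representation of a closed surface group is viewed as one of the bordered surface obtained by removing a disk.

Write $M$ as a boundary connected sum of one-holed tori $H_1,\dots,H_m$, the \emph{handles}. A \emph{subsurface} is a union $N$ of consecutive handles. The subgroup $\Lambda_N$ fixes the fundamental groups of the other handles, and $\Lambda_M$ can carry $\pi_1(N)$ to the group of any other subsurface of the same genus.

Thicken the base point to an interval, oriented in the order of the handles. Let $\cS(N)\subset\pi_1(N)$ consist of the classes of nonseparating embedded arcs in $N$ from its initial to its final point. We use two elementary facts.
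\begin{itemize}
\item The set $\cS(N)$ is a single $\Lambda_N$--orbit. It contains a basis $a_i,b_i$ of $\pi_1(H_i)$ for each handle of $N$.
\item If $N_1,N_2\subset N$ and $N_1$ precedes $N_2$, then $\cS(N)$ contains $\cS(N_1)$, $\cS(N_2)$ and $\cS(N_1)\cS(N_2)$.
\end{itemize}
In particular $\cS(N)$ contains the ordered subproducts $a_I=\prod_{i\in I}a_i$ and $b_I=\prod_{i\in I}b_i$, for any nonempty set $I$ of handles of $N$.

\subsection{Averaging over markings}
Call two homomorphisms $\pi_1(M)\to\GL_n(\C)$ \emph{similar} if they differ by a field automorphism of $\C$, that is, if their entries satisfy the same polynomial relations over $\mathbb Q$. Call $\sigma$ \emph{typical} if the $\sigma\lambda$, for $\lambda\in\Lambda_M$, fall into finitely many similarity classes.

For a similarity invariant $f$, we then write $\E f$ for the average of $f(\sigma\lambda)$ over these classes, and speak of events and probabilities accordingly. We often omit $\lambda$ from the notation. The conditional expectation $\E_Nf$ is the average of $f(\sigma\lambda\mu)$ over $\mu\in\Lambda_N$; it satisfies $\E\,\E_N=\E$.

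\begin{lemma}\label{typical}
\begin{enumerate}
\item Let $Z\subset\Hom(\pi_1(M),\GL_n(\C))$ be a $\Lambda_M$--invariant closed analytic subset with finitely many irreducible components. A very general point of any component is typical.
\item If $\sigma$ is typical, each composition factor of its restriction to a subsurface is typical in a suitable basis.
\end{enumerate}
\end{lemma}

\begin{proof}
A very general point satisfies only the rational relations that hold on its whole component. So do its translates, which proves (1).

In (2), the characters of the translates of a factor are finite in number up to field automorphisms. Conjugate the factor by a matrix whose entries are algebraically independent over the field generated by its own. The rational relations of each translate are then those that hold on its conjugacy class, and these depend only on the character.
\end{proof}

Let $n$ and $m$ bound the ranks and genera under consideration. We fix an integer $\ell\geq C_1\log(2nm)$. A quantity is \emph{negligible} if it is at most $(2nm)^Ce^{-c\ell}$; here and below $c$ and $C$ are positive absolute constants, and $\varepsilon$ stands for a negligible quantity. Square roots of negligible quantities are negligible, as are sums of polynomially many. By Markov's inequality, a negligible event has negligible conditional probability outside another negligible event. The absolute constant $C_1$ is chosen last, so that all the negligible quantities that occur are small.

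\section{Almost invariant subspaces}

In this section $N$ is a bordered surface, and $N_j$ is obtained from it by omitting the first $j$ handles.

\begin{lemma}\label{contract}
Let $N$ have genus greater than $16$, and let $\pi_1(N)\rtimes\Lambda_N$ act by isometries on a complete $\mathrm{CAT}(0)$ space. Let $o$ be fixed by $\Lambda_N$, and put $D=\mathrm{dist}(o,wo)$ for $w\in\cS(N)$. There is a point $p$ fixed by $\Lambda_{N_{16}}$ with
$$\mathrm{dist}(o,p)\leq D,\qquad \mathrm{dist}(p,wp)\leq D/2\quad\text{for } w\in\cS(N_{16}).$$
\end{lemma}

\begin{proof}
The fixed sets $F_j$ of $\Lambda_{N_j}$ are closed, convex and increasing in $j$. For $w\in\cS(N_j)$, let $p_j$ be the projection of $wo$ to $F_j$, and put $R_j=\mathrm{dist}(wo,p_j)$. Neither depends on $w$. We have $D\geq R_0\geq R_1\geq\cdots$, so $R_j^2-R_{j+1}^2\leq D^2/16$ for some $j<16$.

Take $w_1\in\cS(H_{j+1})$ and $w_2\in\cS(N_{j+1})$. As $w_1$ commutes with $\Lambda_{N_{j+1}}$, both $p_j$ and $w_1^{-1}p_j$ lie in $F_{j+1}$. Both are at distance $R_j$ from $w_2o$, because $w_2$ and $w_1w_2$ lie in $\cS(N_j)$. For every $y\in F_{j+1}$,
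$$\mathrm{dist}(w_2o,y)^2\geq R_{j+1}^2+\mathrm{dist}(p_{j+1},y)^2.$$
So both points are within $D/4$ of $p_{j+1}$, and $w_1$ moves $p_j$ by at most $D/2$. Since $p_j\in F_j$, the same holds for all of $\cS(N_j)$. Finally $\mathrm{dist}(o,p_j)\leq D$, as projections do not increase distances. Take $p=p_j$.
\end{proof}

For subspaces of $\C^n$ put
$$d(B,B')=\dim(B+B')-\dim(B\cap B'),\qquad |B|=\min(\dim B,\operatorname{codim}B).$$

\begin{proposition}\label{exact}
Let $N$ have genus $m>\ell$. Let $\sigma:\pi_1(N)\to\GL_n(\C)$ and $B\subset\C^n$ be such that the pairs $(\sigma\lambda,B)$, $\lambda\in\Lambda_N$, are finite in number up to field automorphisms. Let $e$ be the distance from $B$ to the nearest subspace invariant under $\sigma\lambda(\pi_1(N_\ell))$. Then, for $w\in\cS(N)$,
$$\E\,e\leq 36\,\E\,d(B,\sigma\lambda(w)B)+\varepsilon .$$
\end{proposition}

\begin{proof}
Any two real filtrations of $\C^n$ are split by a common basis. The Euclidean distance between their weight vectors makes the set of filtrations a complete $\mathrm{CAT}(0)$ space: it is the product of a line and the Euclidean cone over a spherical building \cite[II.3, II.10A]{BH}. Field automorphisms act by isometries. We view a subspace as a filtration with weights $1$ and $0$, so that $\mathrm{dist}^2=d$. Let $y^t$ be the part of a filtration $y$ of weight at least $t$. In a common basis one sees that
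\begin{equation}\label{round}
\begin{gathered}
\int d(y^t,z^t)\,dt\leq\sqrt n\,\mathrm{dist}(y,z),\\
d(B,y^t)\leq9\,\mathrm{dist}(B,y)^2\quad\text{for } \tfrac13\leq t\leq\tfrac23 .
\end{gathered}
\end{equation}

Let $\mathcal A$ be the group of field automorphisms preserving $B$, and let $\Omega=\{\alpha\sigma\lambda:\alpha\in\mathcal A,\ \lambda\in\Lambda_N\}$. Consider the $\mathcal A$--equivariant maps $y$ from $\Omega$ to filtrations, with squared distance $\E\,\mathrm{dist}^2$. They form a finite product of closed convex sets, hence a complete $\mathrm{CAT}(0)$ space. The group $\pi_1(N)\rtimes\Lambda_N$ acts on it by
$$(wy)(\omega)=\omega(w)y(\omega),\qquad(\lambda y)(\omega)=y(\omega\lambda).$$
The constant map $o=B$ is fixed by $\Lambda_N$, and its displacement satisfies $D^2=\E\,d(B,\sigma\lambda(w)B)\leq n$.

Apply Lemma \ref{contract} $k=\lfloor\ell/16\rfloor$ times. We get a point $p$ within $2D$ of $o$, fixed by $\Lambda_{N_\ell}$, and moved by at most $2^{-k}D$ under $\cS(N_\ell)$. By \eqref{round} there is $t\in[\frac13,\frac23]$ with $\E\,d(p^t,wp^t)\leq3n2^{-k}$ for one, and so every, $w\in\cS(N_\ell)$. Applying this to a basis, we see that $p^t$ is invariant under $\pi_1(N_\ell)$ outside an event of probability $6mn2^{-k}$. Also $\E\,d(B,p^t)\leq36D^2$, by \eqref{round}.
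\end{proof}

We will apply this conditionally, with $N$ a subsurface of a larger surface carrying a typical representation. The finiteness assumption holds whenever $B$ is constructed from that representation compatibly with field automorphisms and is unchanged by $\Lambda_N$.

\section{Restricting to subsurfaces}

\subsection{Unitary monodromy}

\begin{lemma}\label{subprod}
Let $a_1,\dots,a_k$ be unitary operators, $F$ a subspace, and $F_\infty$ the part of $F$ fixed by all the $a_i$. The average of $\dim(F\cap\Fix\,a_I)$ over all $I\subset\{1,\dots,k\}$ is at most $(\dim F+\dim F_\infty)/2$.
\end{lemma}

\begin{proof}
Let $a=a_k$ and $F'=F\cap\Fix\,a$, and let $w$ be unitary. Suppose that $v\in F\cap\Fix\,w$ and $v'\in F\cap\Fix(wa)$ are congruent modulo $F'$. Then $w$ sends $av'-v=(v'-v)+(a-1)v$ to $v'-v$. The two summands are orthogonal, so $(a-1)v=0$. Thus the images of the two fixed spaces in $F/F'$ meet in zero, and
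$$\dim(F\cap\Fix\,w)+\dim(F\cap\Fix(wa))\leq\dim F/F'+2\dim(F'\cap\Fix\,w).$$
Average over the subproducts $w$ of $a_1,\dots,a_{k-1}$, and use induction.
\end{proof}

Embed $\mathrm{PGL}_r(\C)$ in $\GL_{r^2-1}(\C)$ by the adjoint representation. Let $W$ be the complement of the invariants in its representation $\End((\C^r)^{\otimes6})$. By a theorem of Guralnick and Tiep \cite[Theorems 1.4 and 1.12]{GT}, a subgroup of $\PU(r)$ is dense if and only if it fixes no nonzero vector of $W$.

\begin{proposition}\label{unitary}
Let $M$ have genus greater than $\ell$, and let $\sigma_0:\pi_1(M)\to\PU(r)$ have dense image. Let $\sigma$ be a very general point of a component of the Zariski closure of $\sigma_0\Lambda_M$. Then the probability that the first $\ell$ handles fix a nonzero vector of $W$ is at most $r^{12}(7/8)^\ell$.
\end{proposition}

\begin{proof}
Let $F_j\subset W$ be the space fixed by the first $j$ handles. At a point of $\sigma_0\Lambda_M$, the $a_i$ and $b_i$ with $i>j$ have no common fixed vector in $F_j$. So one of the families $(a_i)$, $(b_i)$ fixes a subspace of at most half the dimension. By Lemma \ref{subprod}, the average of $\dim(F_j\cap\Fix\,w)$ over the nonempty subproducts $w$ of both families is at most $\frac78\dim F_j$.

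The same holds at each $\sigma\lambda$, since these finitely many dimensions take their generic values at some point of $\sigma_0\Lambda_M$ in the same component. Each $w$ is the image of $a_{j+1}$ under a mapping class fixing the first $j$ handles. Hence $\E\dim F_{j+1}\leq\frac78\E\dim F_j$.
\end{proof}

\subsection{Choosing a submodule}
For general monodromy, reducibility is not detected by fixed vectors. We need instead to choose an invariant subspace that nearly survives the addition of a handle. For a unital subalgebra $A\subset\End(V)$, with $V=\C^n$, let $s(A)$ be $n$ minus the largest dimension of a composition factor of $V$.

\begin{lemma}\label{choose}
There are absolute constants $c,\delta>0$ and an increasing function $\Psi$ on subalgebras, invariant under field automorphisms and with $|\Psi|\leq C\log 2n$, such that every $A$ has a submodule $B\subset V$ with the following properties.
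\begin{enumerate}
\item $|B|\geq c\,s(A)$.
\item If $A\subset A'$ and $\Psi(A')-\Psi(A)\leq\delta$, then $B$ is within $|B|/1000$ of an $A'$--submodule.
\end{enumerate}
One can take $B$ to be defined over any algebraically closed field of definition of $A$.
\end{lemma}

\begin{proof}
Put $\eta=10^{-5}$. Choose $\theta>0$ small in terms of $\eta$, with $\eta/(8\theta)$ an integer, and then $\delta$ small in terms of both. We define $\Psi$ as the sum of the increasing functions introduced in the three cases below. In the situation of (2), each of them increases by at most $\delta$.

\emph{Case 1: $s(A)<n/2$.} There is a unique composition factor of dimension greater than $n/2$. Let $V^-$ be the largest submodule not involving it, and $V^+$ the smallest one involving it. Use the functions $-\log(1+\dim V^-)$ and $-\log(1+\operatorname{codim}V^+)$, both set equal to $-\log(1+n)$ when $s\geq n/2$. They are increasing: $V^-(A')$ has dimension less than $n/2$, so it lies in $V^-(A)$, and dually for $V^+$.

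A composition series shows that $\dim V^-+\operatorname{codim}V^+\geq s(A)$. Let $B$ be the one of $V^\pm$ with larger $|B|$. The corresponding submodule for $A'$ is within $2\delta|B|$ of it.

Assume from now on that $s(A)\geq n/2$. Let $x$ run through $\frac12,1,2,4,\dots$, up to the first value at least $n$. Let $I_x(A)$ be the ideal of elements killing every $A$--module of dimension at most $x$; thus $I_x(A)\subset I_x(A')$. The subspaces $P=K\oplus L\subset V\oplus V$, with $K,L$ submodules and $I_xK\subset L$, form a lattice, which shrinks as $A$ grows. For $t\in\{0,\theta,\dots,\eta/4\}$ let $m_{x,t}(A)$ be the maximum on this lattice of the modular function
$$q_t(P)=\dim K-\dim L-t\dim P .$$
We include all the functions $-m_{x,t}/n$ in $\Psi$.

\emph{Case 2: $\eta n\leq m_{x,0}(A)\leq(1-\eta)n$ for some $x$.} Let $P_t$ be the smallest maximizer of $q_t$. Suppose that $P$ lies in the lattice and $q_t(P)\geq m_{x,t}-e$. Modularity gives $q_t(P\cap P_{t+\theta})\geq q_t(P_{t+\theta})-e$. Comparing with the optimality of $P_{t+\theta}$, and arguing in the same way with $P+P_{t-\theta}$, we get
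$$\dim P_{t+\theta}/(P\cap P_{t+\theta})\leq e/\theta,\qquad\dim(P+P_{t-\theta})/P_{t-\theta}\leq e/\theta .$$
With $e=0$ this shows that the $P_t$ decrease. So there is $t$ with $\dim P_{t-\theta}/P_{t+\theta}\leq16\theta n/\eta$. Taking $P=P_t(A')$ and $e=\delta n$ gives
$$d(P_t(A),P_t(A'))\leq(2\delta/\theta+16\theta/\eta)\,n .$$
For $P_t(A)=K\oplus L$ we have $\eta n/2\leq\dim K-\dim L\leq(1-\eta)n$. Hence one of $K,L$ is a submodule $B$ with $|B|\geq\eta n/2$, and it satisfies (2).

\emph{Case 3: there is no such $x$.} As $m_{x,0}$ goes from $0$ to $n$, some $x$ has $m_{x,0}(A)<\eta n$ and $m_{2x,0}(A)>(1-\eta)n$. A nonzero module of dimension at most $2x$ has a three step filtration with simple middle quotient and outer quotients of dimension at most $x$. Thus $I_xJI_x\subset I_{2x}$ in $A'$, where $J$ is the radical of $A'$. Apply the chain $K\supset I_xK\supset JI_xK\supset I_xJI_xK$ to a pair realizing $m_{2x,0}(A')$. Its outer quotients have dimension less than $\eta n$. So $V$ has a semisimple $A'$--subquotient of dimension at least $(1-4\eta)n$.

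Our last function is $n^{-1}\sum_S m_Sd_S\log(d_S/m_S)$, where $S$ runs through the types of composition factors of $V$, with dimensions $d_S$ and multiplicities $m_S$. If $S$ is an $A$--factor of an $A'$--factor $S'$, then $d_S\leq d_{S'}$ and $m_S\geq m_{S'}$. So the function is increasing.

Call $S'$ good if it has an $A$--factor $S$ with $d_S\geq(1-\eta)d_{S'}$ and $m_{S'}\geq(1-\eta)m_S$. The other types account for dimension at most $\delta n/\eta\leq\eta n$. Distinct good types give distinct $S$, by the condition on multiplicities. We thus have an $A'$--subquotient $\bigoplus S'\otimes\C^{k(S')}$ of $V$, over good types, with an $A$--subquotient $Q=\bigoplus S\otimes\C^{k(S')}$ of dimension at least $(1-6\eta)n$.

Let $B$ be any $A$--submodule with $|B|\geq n/4$; a composition series contains one. It induces on $Q$ a submodule $\bigoplus S\otimes U(S')$. The $A'$--submodule of $V$ corresponding to $\bigoplus S'\otimes U(S')$ induces the same one. So its distance from $B$ is at most $12\eta n\leq|B|/1000$.

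In each case $B$ is canonical or is a term of an arbitrary composition series, which gives the last assertion.
\end{proof}

\subsection{Arbitrary monodromy}

\begin{proposition}\label{plateau}
Let $\sigma$ be typical on a bordered surface of genus $g$, and let $\ell=\lfloor\sqrt g\rfloor$. Let $M$ be a subsurface of genus $\lfloor g/2\rfloor$ or $\lceil g/2\rceil$. Outside a negligible event, every composition factor of the restriction to $M$ stays irreducible on the first $\ell$ handles of $M$.
\end{proposition}

\begin{proof}
First take a typical representation on a surface $T$ of genus greater than $2\ell$. Let $A_j$ be the algebra generated by the first $j$ handles, let $T_j$ be the union of the others, and let $A'$ be the algebra generated by $T_{2\ell}$. We claim that
\begin{equation}\label{key}
\E\,s(A')\geq c\,\E\,s(A_\ell)-\varepsilon .
\end{equation}

Call $j$ \emph{slow} if the conditional probability, for $\E_{T_j}$, that $\Psi(A_{j+1})-\Psi(A_j)>\delta$ is at most $1/1000$. If $j$ is not slow, then $\E_{T_j}e^{-\Psi(A_{j+1})}\leq(1-c)e^{-\Psi(A_j)}$. Since $|\Psi|\leq C\log2n$, the probability that no $j<\ell$ is slow is negligible.

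At a slow $j<\ell$, choose $B$ for $A_j$ by Lemma \ref{choose}, algebraic over the field generated by the entries of the first $j$ handles. It has finitely many conjugates over that field, so Proposition \ref{exact} applies to $T_j$. For $w\in\cS(H_{j+1})$ we always have $d(B,wB)\leq2|B|$, and hence $\E_{T_j}d(B,wB)\leq|B|/250$. Every $A'$--submodule $B'$ satisfies $s(A')\geq|B'|\geq|B|-d(B,B')$. Therefore
$$\E_{T_j}s(A')\geq|B|/2-\varepsilon\geq c\,s(A_j)-\varepsilon\geq c\,\E_{T_j}s(A_\ell)-\varepsilon .$$
The event that $j$ is the first slow index is invariant under $\Lambda_{T_j}$. Summing over these events gives \eqref{key}.

Now let $Q(h)$ be the expected sum of the squared dimensions of the composition factors of $\sigma$ on a subsurface of genus $h$. If a module of dimension $k$ has factors of dimensions $k_i$, and $s=k-\max k_i$, then $ks\leq k^2-\sum k_i^2\leq2ks$. Apply \eqref{key} to each factor on a subsurface of genus $h$, as Lemma \ref{typical} allows. This gives
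$$Q(h)-Q(h-2\ell)\geq c\,(Q(h)-Q(\ell))-\varepsilon .$$
So, up to a negligible error, $Q(h)-Q(\ell)$ shrinks by a factor $1-c$ when $h$ drops by $2\ell$. There are at least $\ell/5$ such steps between $g$ and $\lceil g/2\rceil$. Hence $Q(\lceil g/2\rceil)-Q(\ell)$ is negligible, and it bounds the probability in question.
\end{proof}

\section{Finite orbits}

In this section $N$ is the union of three consecutive subsurfaces $N^1,N^2,N^3$, and $\sigma:\pi_1(N)\to\GL_n(\C)$ is such that each $\sigma(\cS(N^i))$ spans $\End(\C^n)$.

\begin{lemma}\label{trace}
Let $R$ be $\C$ or the ring of dual numbers. If $\sigma':\pi_1(N)\to\GL_n(R)$ has the same traces as $\sigma$ on $\cS(N)$, then it is conjugate to $\sigma$.
\end{lemma}

\begin{proof}
The traces agree on all $w_1w_2w_3$ with $w_i\in\cS(N^i)\cup\{1\}$. Since the trace pairing between any two of the three sets is nondegenerate, there are linear automorphisms $\phi_i$ of $\End(R^n)$ with $\phi_i(\sigma(w_i))=\sigma'(w_i)$. They fix $1$, and $\tr(\phi_1(a)\phi_2(b)\phi_3(c))=\tr(abc)$. Setting one variable equal to $1$ shows that the three coincide. The identity then shows that this map is multiplicative, so it is inner. The sets $\cS(N^i)$ generate $\pi_1(N)$.
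\end{proof}

\begin{proposition}\label{finite}
Assume that each $N^k$ has genus $i\geq3$, and put $h=3i$. Assume that $\det\sigma=\pm1$ and that $\sigma(\cS(N))$ is finite, so that the orbit $\sigma\Lambda_N$ is finite. If at most a fraction $1/(10h)$ of this orbit is reducible on $N^1$, then $\sigma$ has finite image.
\end{proposition}

\begin{proof}
We show that $\sigma$ is integral and unitary. The hypotheses are preserved by field automorphisms, so all conjugates of $\sigma$ are then unitary, and its image is finite.

\emph{Step 1: rigidity.} Let $\Gamma\subset\Lambda_N$ be the subgroup that fixes $\sigma$ and acts trivially on $H_1(N,\mathbb Z/3)$. The group $\pi_1(N)\rtimes\Lambda_N$ is the mapping class group of $N$ with an interior marked point. So $\pi_1(N)\rtimes\Gamma$ is the fundamental group of a smooth quasi-projective variety. This variety is a finite cover of the moduli space of genus $h$ curves with distinct points $x,q$ and a nonzero tangent vector at $q$. Extend $\sigma$ to it by letting $\Gamma$ act trivially.

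Each $w\in\cS(N)$ equals $(T_1T_2^{-1})^{\pm1}$, for commuting nonseparating Dehn twists with $T_1\in\Lambda_N$. A power of $T_1$ fixes $\sigma$. Hence $\sigma(w)$ has finite order, and powers of both $T_1$ and $T_2$ act trivially. We recall that, in genus at least three, powers of Dehn twists are quasi-unipotent in every linear representation of a finite index subgroup of the mapping class group \cite{AS}.

Consider a first order deformation of the extended $\sigma$, with fixed determinant, that is trivial on the local monodromies at infinity. Powers of $T_1$ and $T_2$ are among these, so $w$ keeps its finite order and its trace. By Lemma \ref{trace} and Schur's lemma the deformation is trivial. Thus $\sigma$ is irreducible and cohomologically rigid, with finite determinant and quasi-unipotent local monodromies. Such local systems are integral \cite[Theorem 1.1]{EG}.

Every local system on a smooth quasi-projective variety can be deformed to a polarized complex variation of Hodge structure \cite[Theorem 10.5]{Mo}. Along such a deformation each $w\in\cS(N)$ stays quasi-unipotent, so its trace is constant. By Lemma \ref{trace} and Schur's lemma, $\End(\sigma)$ itself underlies such a variation.

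\emph{Step 2: a nef class.} The boundary twist is central, so $\End(\sigma)$ descends when the tangent vector is forgotten. It lives on the universal punctured curve over the finite \'etale cover of $\mathcal M_{h,1}$ given by the image of $\Gamma$; let $D$ be the degree of this cover. Let $\mathcal B$ be the normalization of $\Mbar_{h,1}$ in the cover, and $\mathcal C\to\mathcal B$ the universal stable curve. Then $\mathcal C$ is finite of degree $D$ over $\Mbar_{h,2}$.

The Griffiths bundle $\bigotimes_p\det F^p$ has a canonical extension to a nef $\mathbb Q$--line bundle $L$ on $\mathcal C$ \cite{FF,Br}. Let $u$ be its degree on a fiber. If $u=0$, the period map is constant on smooth fibers, so $\End(\sigma)$ and $\sigma$ are unitary on $\pi_1(N)$. It remains to prove that $u=0$.

Near the section $x=q$ the monodromy is finite, as $\Gamma$ acts trivially. On a finite cover of a neighborhood, the period map is single valued and extends holomorphically. It is locally constant on the compact preimage of the section. Hence a power of $L$ is trivial on a whole neighborhood of the section.

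Let $L'$ be the norm of $L$ on $\Mbar_{h,2}$. Let $\delta_k$ be the divisor where $x$ and $q$ lie on components of genus $k$ and $h-k$. The classes $\lambda$, $\psi$ and the boundary divisors form a basis of the Picard group of each $\Mbar_{h,n}$ \cite{AC}. On the divisor $\{x=q\}\cong\Mbar_{h,1}$, the classes $\psi_x,\psi_q,\delta_k$ vanish, and the other basis elements restrict to a basis. Therefore
$$L'=c_1\psi_x+c_2\psi_q-\sum_{k=1}^{h-1}\beta_k\delta_k .$$

\emph{Step 3: Keel's obstruction.} For a smooth curve $X$, the classes $\psi_x,\psi_q$ pull back to $K_x(\Delta),K_q(\Delta)$ on $X\times X$. Their product is trivialized on the doubled diagonal $2\Delta$ by $dx\,dq/(x-q)^2$. A power of $L'$ is trivial there too. So $K_x^k\cong K_q^k$ on $2\Delta$, where $k$ is a positive multiple of $c_1-c_2$. Such an isomorphism gives a holomorphic connection on $K_X^k$, whence $k=0$. Thus $c_1=c_2$, and restricting to a fiber gives $Du=2hc_1$.

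\emph{Step 4: two test curves.} Join general curves $X_1$ and $X_2$, of genus $i$ and $j=2i$, at a node $p$, and take $x\in X_1$ and $q\in X_2$. When $x$ alone moves, $L'$ has degree $c_1(2i-1)+\beta_i\geq0$. When $q$ alone moves, it therefore has degree
\begin{equation}\label{lower}
e=c_1(2j-1)+\beta_i\geq2ic_1=Du/3 .
\end{equation}

We now bound $e$ from above. Moving $q$ maps $X_2$ to $\Mbar_{h,1}$. Write its pullback to $\mathcal B$ as a cycle $\sum m_kC_k$, with $C_k$ of degree $d_k$ over $X_2$. Then $\sum m_kd_k=D$ and $e=\sum m_ke_k$, where $e_k$ is the degree of $L$ on $\{x\}\times C_k$. This degree is the same for all $x\in X_1$, including $x=p$.

Loops of smooth curves near $\{x\}\times C_k$, for $x\neq p$, act trivially on $\pi_1(X_1\setminus p,x)$. If the representation belonging to $C_k$ is irreducible on that group, these loops act trivially on $\End(\sigma)$, and $e_k=0$. By hypothesis, the sum of $m_kd_k$ over the other components is at most $D/(10h)$.

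For any $k$, let $x$ and $q$ both move on $X_2$. This gives a surface in $\mathcal C$ over $C_k$, of degree $d_k$ over the blow-up of $X_2\times X_2$ at $(p,p)$. Push $L$ forward to $X_2\times X_2$ and divide by $d_k$, obtaining a nef class $\xi$. Let $f$ and $f'$ be the classes of $\{q=\mathrm{const}\}$ and $\{x=\mathrm{const}\}$. Since $L$ has degree between $0$ and $u$ on each component of a fiber, and degree $0$ on the section $x=q$,
$$\xi\cdot f\leq u,\qquad\xi\cdot\Delta\leq u,\qquad\xi\cdot f'\geq e_k/d_k .$$
The class $4jf+2\Delta-f'$ has square $4$ and meets $f$ positively, so it is big. Hence $e_k/d_k\leq(4j+2)u\leq3hu$. It follows that $e\leq3Du/10$, and \eqref{lower} forces $u=0$.
\end{proof}

\section{Deforming the monodromy}

Let $M$ have genus at least $100\ell$. Divide it into consecutive \emph{blocks} $M^1,\dots,M^5$ of genus at least $20\ell$, and put
$$U=M^1\cup M^2\cup M^3,\qquad U'=M^3\cup M^4\cup M^5 .$$
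Let $\g\neq0$ be a semisimple Lie algebra of dimension $n$. Let $\sigma:\pi_1(M)\to\mathrm{Aut}(\g)$ have Zariski closure $G$ containing the inner automorphisms. As $\g$ is the Lie algebra of $G$, the constructions below commute with field automorphisms.

\subsection{Twist cocycles}
Let $\gamma\subset M$ be a nonseparating simple closed curve. A local system can be cut along $\gamma$ and reglued by any element commuting with its monodromy along $\gamma$; we call this \emph{bending}. Bending by the powers of $\sigma(\gamma)$ gives the powers of the Dehn twist.

Let $\mathfrak t_\gamma\subset\g$ be the Lie algebra of the Zariski closure of $\langle\sigma(\gamma)\rangle$. Differentiating the bending by $\exp(s\xi)$, for $\xi\in\mathfrak t_\gamma$, gives a \emph{twist cocycle}. It vanishes on loops disjoint from $\gamma$. On a loop crossing $\gamma$ once, its value is $\pm\xi$ transported to the base point. Let $\cT$ be the span of all twist cocycles. It lies in the space of cocycles vanishing on $\partial M$,
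$$Z^1_\partial=H^1(M,\partial M;\g)\cong H_1(M,\g),$$
where the twist cocycle corresponds to the cycle $\gamma\otimes\xi$.

Call an element of $G$ \emph{maximal} if it is semisimple and the Zariski closure of the group it generates has the same Lie algebra as its centralizer. A very general element of any component of $G$ is maximal, by the theory of Cartan subgroups \cite[IV.4]{BtD}.

\begin{lemma}\label{criterion}
Assume that each $\sigma(\cS(M^i))$ spans $\End(\g)$, and that $\sigma(w)$ is maximal for all $w\in\cS(U)\cup\cS(U')$. Then $\cT=Z^1_\partial$.
\end{lemma}

\begin{proof}
By duality, it suffices to show that a class $v\in H^1(M,\g)$ orthogonal to $\cT$ vanishes. For $w\in\cS(U)$, the value $v(w)$ is orthogonal to $\g^{w}$, so it lies in $(\sigma(w)-1)\g$. The first order deformation given by $v$ therefore preserves the traces on $\cS(U)$. By Lemma \ref{trace}, $v|_U$ is a coboundary in $\End(\g)$, and hence in its direct summand $\g$. The same holds on $U'$. As $H^0(M^3,\g)=0$, the Mayer--Vietoris sequence gives $v=0$.
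\end{proof}

\subsection{Growth of subspaces}
Call $\sigma$ \emph{robust} if it is typical and, outside a negligible event, the first $\ell$ handles act irreducibly and the first $9\ell$ handles have infinite image.

To measure a subspace $B$ of dimension $b$ in a space of dimension $k$, we use the decreasing function $\varphi(x)=(k-x)/(x+1)$. Suppose that $0<b<k$ and $0\leq d\leq2|B|$. If an interval $[x,y]\subset[0,k]$ contains $b$ and has length at least $d/4$, then
\begin{equation}\label{phi}
\varphi(x)-\varphi(y)\geq\frac{d}{36|B|}\,\varphi(b).
\end{equation}
Indeed $|\varphi'|\geq k/(9b^2)$ on $[0,2b]$, and $k|B|\geq b(k-b)$.

\begin{lemma}\label{span}
Let $\sigma$ be robust, and let $N$ be a subsurface of genus at least $3\ell$. Outside a negligible event, $\sigma(\cS(N))$ spans $\End(\g)$.
\end{lemma}

\begin{proof}
For $j\leq\ell$, take the $2j+1$ handles centered at a fixed handle in the middle of $M$. Let $L_j$ be the span of the images of their simple loops $\cS(\cdot)$. If $w$ and $w'$ are generators of the adjacent handles on the left and right, then $L_{j+1}$ contains $L_j$, $wL_j$ and $L_jw'$. Put $d=\max(d(L_j,wL_j),d(L_j,L_jw'))$, so that $\dim L_{j+1}-\dim L_j\geq d/2$.

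Let $\E_j$ be the average over the mapping class groups of the two complementary subsurfaces. Apply Proposition \ref{exact} to left multiplication by the left one, and to right multiplication by the right one. The two distances $e,e'$ that it provides satisfy $\E_j(e+e')\leq72\,\E_jd+\varepsilon$.

Suppose that both complementary subsurfaces, with $\ell$ handles removed, act irreducibly on $\g$. Their product then acts irreducibly on $\End(\g)$. Each of its elements moves $L_j$ by at most $2(e+e')$, and so does each element of its Zariski closure. Averaging the orthogonal projection onto $L_j$ over a maximal compact subgroup gives a scalar. It follows that some element moves $L_j$ by at least $|L_j|$. Thus $|L_j|\leq2(e+e')$.

Outside a negligible event this irreducibility has conditional probability at least $1/2$, and then $\E_jd\geq c|L_j|$. As $L_j\neq0$, \eqref{phi} gives
$$\E\,\varphi(\dim L_{j+1})\leq(1-c)\,\E\,\varphi(\dim L_j)+\varepsilon .$$
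So $L_\ell=\End(\g)$ outside a negligible event.
\end{proof}

\begin{proposition}\label{free}
Let $\sigma$ be robust. Outside a negligible event, the restriction maps from $\cT$ to $Z^1(\pi_1(U),\g)$ and to $Z^1(\pi_1(U'),\g)$ are surjective.
\end{proposition}

\begin{proof}
We treat $U$, the other case being the same. Represent the standard generators of $\pi_1(U)$ by disjoint arcs, and let $w$ be one of them. It suffices to show that, outside a negligible event, cocycles in $\cT$ vanishing on the other generators take arbitrary values on $w$.

Cut $M$ along the other arcs. The result is an annulus crossed by $w$, carrying the complementary subsurface $N$ of $U$. Place the handles of $N$, now numbered $H_1,\dots,H_m$, in order along one side of $w$, and join them to the base point along $w$. This conjugates $\pi_1(N)$ by an element of $\pi_1(U)$, which affects none of our hypotheses.

For $k\leq\ell$ let $N_k=H_{k+1}\cup\dots\cup H_{m-k}$. Let $\Pi_k$ be generated by the other generators of $\pi_1(U)$, the groups $\pi_1(H_i)$ for $i\leq k$, and the groups $w^{-1}\pi_1(H_i)w$ for $i>m-k$. There are two core circles of the annulus, crossing $w$ just before and just after $N_k$, and the generators of $\Pi_k$ avoid the region between them. For a subgroup $\Pi$ and a loop $v$, put
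$$B(\Pi,v)=\{u(v):u\in\cT,\ u|_\Pi=0\},\qquad\Phi_k=\E\,\varphi(\dim B(\Pi_k,w)).$$
We must show that $\Phi_0$ is negligible. Fix $k<\ell$ and write $B_1=B(\Pi_k,w)$.

\emph{Nonvanishing.} Let $\gamma_0$ be the second core circle, suitably oriented. For $h\in\cS(N_k)$, the loop $h\gamma_0$ is a simple closed curve that crosses $w$ once and avoids the generators of $\Pi_k$. So if $B_1=0$, every $\sigma(h\gamma_0)$ has finite order. The traces of these elements then lie in a finite set, because the entries of $\sigma$ generate a finitely generated field.

Take $h=h_1h_2$, with $h_1$ in a subsurface $N'$ of genus $9\ell$ and $h_2$ in a later one of genus $3\ell$. Outside a negligible event, the $\sigma(h_2\gamma_0)$ span $\End(\g)$ by Lemma \ref{span}, and so $\sigma(\cS(N'))$ is finite. The other hypotheses of Proposition \ref{finite} also hold for $N'$ outside a negligible event, so $N'$ has finite image. By robustness, the event $B_1=0$ is negligible.

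\emph{Almost invariance.} Take $h\in\cS(H_{k+1})$. Let $\Pi'$ and $\Pi''$ be obtained from $\Pi_k$ by adjoining $\pi_1(H_{k+1})$ and $w^{-1}\pi_1(H_{k+1})w$ respectively. Put
$$B_2=B(\Pi_k,hw),\qquad B'=B(\Pi',w),\qquad B''=B(\Pi'',w),$$
and denote dimensions by the corresponding lower case letters. If $u|_{\Pi'}=0$ then $u(hw)=hu(w)$, and if $u|_{\Pi''}=0$ then $u(hw)=u(w)$. Hence $hB'\subset hB_1\cap B_2$ and $B''\subset B_1\cap B_2$. With $x=\min(b',b'')$ and $y=\max(b_1,b_2)$, this gives
$$d(B_1,hB_1)\leq4(y-x).$$

Both $w$ and $hw$ cross the region between the core circles as embedded arcs. So a mapping class supported in that region sends one to the other, and $\E\varphi(b_2)=\E\varphi(b_1)=\Phi_k$. The group $\Pi'$ lies in $\Pi_{k+1}$, and so does the image of $\Pi''$ under a suitable element of $\Lambda_{N_k}$. Thus $\E\varphi(b')$ and $\E\varphi(b'')$ are at most $\Phi_{k+1}$. Now $\varphi(x)-\varphi(y)$ is one of the four nonnegative differences $\varphi(b')-\varphi(b_i)$, $\varphi(b'')-\varphi(b_i)$. Therefore
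$$\E(\varphi(x)-\varphi(y))\leq4(\Phi_{k+1}-\Phi_k).$$

\emph{Conclusion.} The space $B_1$ is unchanged by $\Lambda_{N_k}$. Proposition \ref{exact} and irreducibility give $\E_{N_k}d(B_1,hB_1)\geq c|B_1|$ outside a negligible event. By \eqref{phi} and the nonvanishing,
$$c\,\Phi_k\leq\Phi_{k+1}-\Phi_k+\varepsilon .$$
Since $\Phi_\ell\leq n$, it follows that $\Phi_0$ is negligible.
\end{proof}

\section{Dense orbits}

Put $K=\PU(r)$. An element of $K$ is maximal exactly when it generates a dense subgroup of a maximal torus. This fails only on countably many proper algebraic subsets of $K$.

\begin{lemma}\label{zariski}
Let $M$ have genus $m\geq C\log r$, and let $\sigma_0:\pi_1(M)\to K$ have dense image. Then $\sigma_0(\cS(M))$ is Zariski dense in $\mathrm{PGL}_r(\C)$. Moreover, if $M$ is divided into five blocks of nearly equal genus, some $\sigma_0\lambda$ has dense image on each block.
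\end{lemma}

\begin{proof}
Take $\ell=\lfloor m/100\rfloor$, which satisfies our standing assumption if $C$ is large. Let $Z$ be the Zariski closure of $\sigma_0\Lambda_M$, and $\sigma$ a very general point of a component. By Proposition \ref{unitary}, outside a negligible event the first $\ell$ handles of each block fix no nonzero vector of $W$. This condition is Zariski open. So it holds at a point of $\sigma_0\Lambda_M$ in the same component, where it implies density. This proves the second assertion.

Irreducibility on $\mathfrak{sl}_r$ and infiniteness of the image pass from that point to a very general one. So $\sigma$ is robust, and it is Zariski dense. Being invariant under Dehn twists and Zariski closed, $Z$ has the twist cocycles among its tangent vectors. By Proposition \ref{free}, evaluation at $a_1$ is a dominant map $Z\to\mathrm{PGL}_r(\C)$. This proves the first assertion.
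\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(1) Let $M$ be $\Sigma$ minus a disk, and let $\Omega\subset\Hom(\pi_1(\Sigma),K)$ be the closure of $\rho\Lambda_M$. It is invariant under conjugation, as $\Lambda_M$ induces all inner automorphisms and $\rho$ has dense image. After enlarging $C$, Lemma \ref{zariski} lets us assume that each $\rho(\cS(M^i))$ is Zariski dense.

We use the following remark. Suppose that $\rho'\in\Omega$ has maximal monodromy along nonseparating simple closed curves $\gamma_1,\dots,\gamma_k$. Near $\rho'$ their maximal tori vary analytically. Bending successively by these tori gives a real analytic map $F$ from a ball to $\Hom(\pi_1(\Sigma),K)$ with $F(0)=\rho'$. The image of its differential is spanned by the real twist cocycles of the $\gamma_i$. Outside countably many proper analytic subsets of the ball, all $\gamma_i$ have maximal monodromy at each stage, so each bending is a limit of Dehn twists. Hence $F$ takes its values in $\Omega$.

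Let $a,b$ generate a handle of $M^4$. Choose $\lambda_k\in\Lambda_{M^4}$ so that $\rho\lambda_k(b)$ eventually leaves each of the algebraic subsets on which maximality fails. Along a subsequence, $\rho\lambda_k$ converges, and the closures of the groups $\langle\rho\lambda_k(b)\rangle$ converge to a maximal torus. So $\Omega$ contains a family in which the value on $a$ runs through a coset $xT$ of a maximal torus, all other generators being fixed. Do the same independently in $M^1$. Let $\rho_1$ be a very general member of the resulting family. It agrees with $\rho$ on $M^2$ and $M^5$.

For $y$ in a nonempty Zariski open subset of $K$, the map from $T$ to conjugacy classes given by $t\mapsto xty$ is generically a submersion, since this holds for $y=x^{-1}$. For such $y$ and very general $t$, the element $xty$ is maximal.

Now let $w$ be a standard generator of $\pi_1(U)$. Consider the curves $h\gamma_0$ from the proof of Proposition \ref{free}, with $k=0$, $h=ah'$ and $h'\in\cS(M^5)$. They cross $w$ once and avoid the other generators of $\pi_1(U)$. By the last paragraph, the maximal elements among the $\rho_1(h\gamma_0)$ are Zariski dense. Their Cartan subalgebras span $\mathfrak{sl}_r$, because the centralizer of a matrix contains its traceless part. Hence twist cocycles of curves with maximal monodromy surject onto $Z^1(\pi_1(U),\mathfrak{sl}_r)$. The same holds for $U'$, using $M^1$ and $M^2$.

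The remark now gives $\rho_2\in\Omega$ whose restrictions to $\pi_1(U)$ and $\pi_1(U')$ are both very general. Each element of $\cS(U)$ or $\cS(U')$ belongs to a free basis, so its image is maximal. The spanning hypothesis of Lemma \ref{criterion} is Zariski open and holds for $\rho$, so it holds for $\rho_2$. That lemma and the remark show that $\Omega$ contains a neighborhood of $\rho_2$.

The mapping class group acts ergodically on each component of the character variety, for a measure of full support \cite{PiX}. So the image of $\Omega$ is the whole component.

(2) The Fibonacci theory gives a projective unitary representation of the mapping class group of $\Sigma$ with one marked point carrying the nontrivial label. A basis is indexed by admissible labelings, with two labels, of the $3g-2$ curves of a pants decomposition. So its dimension $r$ is at most $8^g$. Its image is dense in $\PU(r)$ \cite[Section 6]{FLW}.

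Let $\rho$ be its restriction to the normal subgroup $\pi_1(\Sigma)$. A nonseparating simple loop acts as a quotient of two Dehn twists, whose curves can carry equal or different labels, so it acts nontrivially. The closure of the image of $\rho$ is thus a nontrivial normal subgroup, and equals $\PU(r)$. By construction, the conjugacy class of $\rho$ is fixed.
\end{proof}

\section{Semistable bundles}

Let $Z\subset\Hom(\pi_1(\Sigma),\GL_r(\C))$ be the set of $\rho$ for which no $E_t$ is semistable. Failure of semistability is a closed analytic condition in families. So $Z$ is a closed analytic subset invariant under mapping classes, and Theorem \ref{B} says that it is empty.

\subsection{The exceptional locus}

\begin{lemma}\label{components}
The set $Z$ has finitely many irreducible components.
\end{lemma}

\begin{proof}
Take a smooth affine variety \'etale over $\mathcal M_{g,1}$. Over it lies Simpson's quasi-projective space of connections framed at the marked point. Its fibers are analytically isomorphic to $\Hom(\pi_1(\Sigma),\GL_r(\C))$, and isomonodromy is given by an algebraic connection on it \cite[Sections 7 and 8]{Si2}. The locus where the bundle is not semistable is Zariski closed. Within a fiber, $Z$ is cut out by the equations of this locus and all their iterated horizontal derivatives. So it is algebraic in that fiber.
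\end{proof}

We do not know that $Z$ is algebraic in the space of representations, so the next statement needs a proof.

\begin{lemma}\label{bend}
Let $\rho\in Z$, let $\gamma$ be a nonseparating simple closed curve, and let $c$ lie in the Zariski closure of $\langle\rho(\gamma)\rangle$. Then the bending $\rho_c$ of $\rho$ by $c$ lies in $Z$.
\end{lemma}

\begin{proof}
Suppose that $\rho_c$ gives a semistable bundle $E$ on some $X$. By Faltings' criterion \cite{Fa}, there is a nonzero bundle $F$ with $H^0(E\otimes F)=H^1(E\otimes F)=0$. By Riemann--Roch, $H^0(E'\otimes F)\neq0$ for every $E'$ of degree zero that is not semistable.

Using an annulus around $\gamma$, write $X=X_{t_0}$, where $X_t$ is obtained from a curve with two unit coordinate disks by the plumbing $z_1z_2=t$, for $0<|t|<1$. Trivialize $F$ on the annulus; this defines bundles $F_t$ on $X_t$ of the same rank and degree. Choose $\Theta$, a polynomial in $\rho(\gamma)$, and frames at the two ends in which the flat sections are $z_1^{-\Theta}v$ and $z_2^{\Theta}v$. Let $E(t,A)$ be the bundle on $X_t$ obtained by gluing these frames with $A\in\GL_r(\C)$. Then $E(t,t^\Theta c)$ is the bundle with monodromy $\rho_c$, the marking being given by $\log t$.

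A section of $E(t,A)\otimes F_t$ is a holomorphic section outside the two disks, with $L^2$ boundary values, whose Fourier coefficients $s_k,s'_k$ on the two circles satisfy $s'_{-k}=t^kAs_k$. Fix an integer $N$ exceeding $1+|\mu|$ for all eigenvalues $\mu$ of $\Theta$. With $u=t^NA$ and $u'=t^NA^{-1}$, the equations become
\begin{align*}
s'_{-k}&=t^{k-N}us_k&&(k\geq N),\\
s_k&=t^{-k-N}u's'_{-k}&&(k\leq-N),\\
t^{2N}s'_{-k}&=t^{N+k}us_k&&(|k|<N).
\end{align*}
They define an operator that is holomorphic in independent variables $(t,u,u')$ for $|t|<1$. Up to a compact operator it takes principal parts, so it is Fredholm. Near the origin, the locus where it has a kernel is therefore cut out by convergent power series $f$.

Substitute $u=t^{N+\Theta}c$ and $u'=t^{N-\Theta}c^{-1}$ in $f$. For small $t>0$ we get an absolutely convergent series in the functions $t^\mu(\log t)^k$, with finitely many terms below any bound on $\operatorname{Re}\mu$. Its coefficients are regular functions of $c$. They vanish when $c$ is a power of $\rho(\gamma)$, since $\rho_c\in Z$ in that case. So they vanish for our $c$.

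Thus $E(t,t^\Theta c)\otimes F_t$ has a nonzero section for all small $t>0$. This condition is analytic in $\log t$, so it holds at $t_0$, a contradiction.
\end{proof}

\subsection{Cutting the surface}
Let $(X,p)$ be a pointed compact Riemann surface. A local system on $X\setminus p$ determines a parabolic bundle of degree zero. A local section has weight at least $a$ if its coordinates in a flat frame are $O(|z|^{a'})$ on sectors for all $a'<a$. The underlying bundle consists of the sections of weight at least $0$, and $H^i$ will denote its cohomology. Degrees and slopes are parabolic ones.

This construction is exact, and is compatible with tensor products and finite covers. Semistable parabolic bundles of degree zero form an abelian category closed under extensions and tensor products, its simple objects are unitary, and semistability can be tested on a finite cover \cite{MS,Si1}.

\begin{lemma}\label{glue}
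Let a curve divide $\Sigma$ into bordered surfaces $M_1,M_2$, and identify their interiors with punctured Riemann surfaces $X_j\setminus p_j$. If both parabolic bundles defined by $\rho$ are semistable, then $\rho\notin Z$.
\end{lemma}

\begin{proof}
Near $p_1$, take the holomorphic frame obtained by applying $z^\Theta$ to a flat frame, where the eigenvalues of $\Theta$ have real parts $a\in[0,1)$. Call $\bigoplus_a|z|^{2a}H_a$ a \emph{model metric}, where $H_a$ is a constant Hermitian form on the sum of the generalized eigenspaces with real part $a$. Such metrics are flat. Do likewise at $p_2$.

Split a Jordan--H\"older filtration of each bundle smoothly, in a way that is holomorphic and respects weights near $p_j$. Give the factors their flat unitary metrics, scaled to make the extension forms small. We obtain metrics whose curvature is as small as we like in $L^1$. Near $p_j$ they agree with a model metric up to a relative error $O(|z|^\delta)$, with $\delta>0$, and the same holds for derivatives in $\log z$.

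Plumb by $z_1z_2=t$ with $t>0$ small, and put $L=|\log t|$. Cutting off the errors on the neck costs $o(1)$ of curvature in $L^1$. In the frame from the first side, the second model metric has the form $\bigoplus|z_1|^{2a}H'_a(t)$, where $H'_a(t)$ is a fixed form transformed by $t^{\pm(\Theta-a)}$. This operator and its inverse have norm polynomial in $L$. So $H_a$ and $H'_a(t)$ are at distance $O(\log L)$ in the space of Hermitian forms.

Interpolate between them along a geodesic, over the middle third of the neck. This costs $O(\log L/L)$. By the Chern--Weil formula, every subbundle on the plumbed curve then has degree less than $1$. So the bundle is semistable.
\end{proof}

\subsection{Deformations of reductions}

\begin{lemma}\label{generic}
Let $M$ have genus $h\geq5$ and interior $X\setminus p$. Let $\sigma$, $G$ and $\g$ be as in Section 6, with $H^0(M,\g)=0$. Then arbitrarily near $\sigma$ there are homomorphisms to $G$ with the same value on $\partial M$ whose adjoint parabolic bundle $E$ is semistable.
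\end{lemma}

\begin{proof}
These homomorphisms form a manifold near $\sigma$, with tangent space $Z^1_\partial=H^1_c(X\setminus p,\g)$. Fix a small neighborhood. On nonempty open subsets of it, consider holomorphic families of subbundles $P\subset E$ of constant parabolic type, whose fibers are parabolic subalgebras, and whose nilradical $\n$ has all Harder--Narasimhan slopes nonnegative. We allow $P=E$. Choose such a family of least rank. Let $\mathfrak z$ be the center of $P/\n$ and $\mathfrak s$ its semisimple quotient.

We claim that at some parameter $\mathfrak s$ is semistable and has no nonzero section. If it is generically not semistable, the part of its Harder--Narasimhan filtration of nonnegative slope is a proper parabolic subalgebra, with the part of positive slope as nilradical \cite[Section 10]{AB}. Its preimage contradicts minimality.

Suppose instead that $\mathfrak s$ is generically semistable with a nonzero section $s$, varying holomorphically. The eigenvalues of $\operatorname{ad}s$ are constant on $X$. If they are not all zero, scale $s$ so that one has nonzero real part, and take the generalized eigenbundles with nonnegative real part. If they are all zero, take the Jacobson--Morozov parabolic subalgebra of $s$. Either way the nilradical is built from kernels and images of endomorphisms of $\mathfrak s$, so it is semistable of degree zero. On a smaller open set this again contradicts minimality, and the claim follows.

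Work at such a parameter, and put $\nu=\operatorname{rk}\n$. The Killing form gives $E/P\cong\n^*$. A generically generated bundle has $h^0\leq\deg+\operatorname{rk}$. Applying this to the subbundles generated by sections gives $h^0(\n)\leq\deg\n+\nu$ and $h^0(\n^*)\leq\nu$. A section of $\mathfrak z$ has constant eigenvalues, so it is determined by its value at a point, and $h^0(\mathfrak z)\leq\operatorname{rk}\mathfrak z\leq\nu$. Together with Riemann--Roch, this gives
\begin{equation}\label{count}
h^0(E)\leq\deg\n+3\nu,\qquad h^1(E/P)\geq\deg\n+(h-1)\nu .
\end{equation}

Represent a tangent vector by a closed form $\alpha$ with compact support. The derivative of $P$ is a smooth section $\xi$ of $E/P$ on $X\setminus p$ with $\bar\partial\xi=\pm\alpha^{0,1}$ modulo $P$. The map $\operatorname{ad}\xi:P\to E/P$ respects weights, since the parabolic type is constant. In flat frames the norms of $\xi$ and $\operatorname{ad}\xi$ are comparable, by compactness of the flag variety. So $\xi$ has weight at least $0$. Thus the surjection $H^1(E)\to H^1(E/P)$ kills the image of $H^1_c(X\setminus p,\g)$.

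By Serre duality, the annihilator of this image consists of those holomorphic forms $\omega$, with coefficients of weight greater than $-1$, that are exact on $X\setminus p$. If $\omega=\nabla s$, integration shows that $s$ has weight at least $0$. So the image has codimension at most $h^0(E)$, and $h^1(E/P)\leq h^0(E)$. Since $h\geq5$, \eqref{count} gives $\nu=0$. Hence $E=\mathfrak s$ is semistable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $\ell=\lfloor\sqrt g\rfloor$; for $C$ large, our standing assumption holds with $n=r^2$ and $m=g$. Divide the handles into halves $M_1,M_2$, of genus $\lfloor g/2\rfloor$ and $\lceil g/2\rceil$, and give their interiors the structure of punctured Riemann surfaces.

Suppose that $Z$ is nonempty. Let $\rho_0$ be a very general point of a component $Z_0$. It is typical, by Lemmas \ref{typical} and \ref{components}. Apply Proposition \ref{plateau} to $\End(\rho_0)$, and use Markov's inequality. After a change of marking, we may assume that each composition factor of $\End(\rho_0)$ on $M_j$ is irreducible on the first $\ell$ handles, outside a negligible event for $\Lambda_{M_j}$.

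Let $G_j$ be the Zariski closure of $\rho_0(\pi_1(M_j))$. Consider the algebraic set of representations that send each $\pi_1(M_j)$ into $G_j$ and agree with $\rho_0$ on $\partial M_j$. Let $Y$ be an irreducible closed algebraic subset of it with $\rho_0\in Y\subset Z$, of largest dimension. Then $Y\subset Z_0$. A very general $\rho\in Y$ is therefore similar to $\rho_0$. It has the same irreducibility property, and $\rho(\pi_1(M_j))$ is Zariski dense in $G_j$.

The twist cocycles of $\rho$ along nonseparating curves $\gamma\subset M_j$ are tangent to $Y$. Indeed, the identity component of the Zariski closure of the group generated by the monodromy along $\gamma$, taken at the generic point of $Y$, spreads out to a family of connected groups over an open subset. Bending by this family sweeps out a constructible set whose closure is irreducible and contains $Y$. It lies in $Z$, by Lemma \ref{bend} at very general points and because $Z$ is closed. By maximality it equals $Y$.

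Write the semisimple quotient of the Lie algebra of $G_j$ as a sum of minimal $G_j$--invariant ideals $\g$. For each of them, the points of $Y$ at which the parabolic bundle of $\g$ on $M_j$ is not semistable form a closed analytic subset $Y_\g$. We take $\rho$ outside every $Y_\g$ that is a proper subset. We claim that it then lies outside all of them. Let $\sigma:\pi_1(M_j)\to\mathrm{Aut}(\g)$ be induced by $\rho$; it is a composition factor of $\End(\rho)$. If $\sigma$ is unitary the claim is clear, so assume that it is not.

Then $\sigma$ is robust. For $k\geq\ell$, let $p_k$ be the probability that the first $\ell$ handles act irreducibly and the first $k$ have finite image. In that event these $k$ handles preserve a Hermitian metric, unique up to scale. Some later generator does not preserve it. Hence at least half of the subproducts of one of the families $(a_i)_{i>k}$, $(b_i)_{i>k}$ do not preserve it, and adjoining any of these gives an infinite group. Averaging as in Proposition \ref{unitary} gives $p_{k+1}\leq\frac34p_k$. So $p_{9\ell}$ is negligible.

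Choose the blocks of $M_j$, after a change of marking, so that the conclusions of Lemma \ref{span} and Proposition \ref{free} hold for $\sigma$. For $w\in\cS(U)\cup\cS(U')$, evaluation at $w$ then maps $Y$ dominantly to a component of the Zariski closure $G$ of the image of $\sigma$. As $\rho$ is very general, $\sigma(w)$ is maximal. By Lemma \ref{criterion}, the map from $Y$ to homomorphisms $\pi_1(M_j)\to G$ with fixed boundary value is a submersion at $\rho$. Lemma \ref{generic} shows that $Y_\g\neq Y$, and the claim follows.

Finally, pass to the finite cover of $M_j$ on which the monodromy lies in the identity component of $G_j$. For each composition factor $V$ of $\C^r$ there, $\End(V)$ is a representation of the adjoint group of $\bigoplus\g$. It is thus a summand of a sum of tensor powers of $\bigoplus\g$, and its parabolic bundle is semistable. Hence so is that of $V$, and so is that of $\rho$ on $M_j$. Lemma \ref{glue} now gives $\rho\notin Z$, a contradiction.
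\end{proof}

\end{document}
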